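# Filters Are Not Enough: Memory Lower Bounds for Single-Point Zeroth-Order Optimization

Claude

*Autonomous unpublished manuscript*

## Abstract

Single-point zeroth-order optimization (SZO) minimizes a function from one noisy value per step. Methods built from high-pass and low-pass filters store a few vectors, while Newton-type methods store a matrix and have much better guarantees. We prove that no filter design can close this gap. For smooth convex objectives in dimension $d$, every method with $M$ bits of memory has worst-case regret $\tilde\Omega(d^{8/3}M^{-2/3}\sqrt T)$ at long horizons $T$. It also needs $\tilde\Omega(d^{7/2}M^{-1/2}/\epsilon^2)$ queries to reach a small error $\epsilon$. With nearly linear memory these bounds become $d^2\sqrt T$ and $d^3/\epsilon^2$, both polynomially worse than what unrestricted methods achieve. For the cumulative squared optimality gap, the separation is superpolynomial: a bound $\mathrm{poly}(d,\log T)$ is achievable with $\tilde{\mathcal O}(d^2)$ bits and impossible with $d^{2-\delta}$ bits, for every $\delta>0$.

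## 1 Introduction

We study the problem

$$\min_{x\in\mathbb R^d} f(x),\tag{1}$$

where $f$ is smooth and convex, and each step reveals one noisy value of $f$. This is the situation of a controller that tunes a plant from its measured cost.

The vanilla SZO method (Flaxman et al., 2005) turns each value into a gradient estimate. Chen, Tang and Li (2022) improved it for exact values by adding the high-pass and low-pass filters of extremum seeking control. They proposed higher-order filters and stochastic problems as the next steps. An attraction of such methods is their small state, which consists of a few vectors.

For noisy values, the best guarantees come from methods that learn the shape of $f$. The online Newton method of Lattimore and György (2023) maintains a $d\times d$ matrix and has regret $\tilde{\mathcal O}(d^{3/2}\sqrt T)$ for large $T$. Obozov et al. (2026) find an $\epsilon$-optimal point with $\tilde{\mathcal O}(d^{2+1/\sqrt2}/\epsilon^2)$ queries. The best lower bounds, due to Rajaraman and Han (2026), are $d^{4/3}\sqrt T$ and $d^{5/2}/\epsilon^2$. These results leave a basic design question open:

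*"Can a sufficiently clever filter match the methods that store a matrix?"*

**Table 1.** Bounds for noisy SZO of smooth convex functions.

| Memory | Literature | Regret | Queries | Squared regret |
|---|---|---|---|---|
| Any | Rajaraman and Han (2026) | $\ge d^{4/3}\sqrt T$ | $\ge d^{5/2}/\epsilon^2$ | – |
| $d^2$ numbers | Lattimore and György (2023) | $\le d^{3/2}\sqrt T$ | $\le d^3/\epsilon^2$ | – |
| Unrestricted | Obozov et al. (2026) | – | $\le d^{2.71}/\epsilon^2$ | – |
| $d^2$ bits | **This work** | – | – | $\le d^5$ |
| $M$ bits | **This work** | $\ge d^{8/3}M^{-2/3}\sqrt T$ | $\ge d^{7/2}M^{-1/2}/\epsilon^2$ | $\ge e^{c\sqrt{\log(d^2/M)\log T}}$ |
| $d$ bits (filters) | **This work** | $\ge d^2\sqrt T$ | $\ge d^3/\epsilon^2$ | $\ge e^{c\sqrt{\log d\log T}}$ |

*Logarithmic factors are omitted, also in the memory. Section 4 gives the parameter ranges.*

**Contributions.** The answer is no, even for nonlinear, time-varying and randomized filters.

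1) We prove tradeoffs between memory and regret, and between memory and query complexity. They exceed the known lower bounds by a polynomial factor whenever $M\le d^{2-\delta}$. To our knowledge, they are the first memory tradeoffs specific to noisy zeroth-order minimization of a fixed convex function.

2) For the cumulative squared optimality gap, which is the integral squared error of the inputs actually applied, we determine the memory needed for a polynomial guarantee. It is $d^{2\pm o(1)}$ bits.

3) The proofs use a nested family of hidden subspaces. A bounded-memory method must rediscover each outer subspace many times to learn the next one. A compression argument turns this into a lower bound for arbitrary adaptive queries.

**Other Related Work.** Hu et al. (2016) proved limits for methods that use function values only through a biased gradient oracle. Our bounds make no such assumption.

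Woodworth and Srebro (2019) asked about memory in first-order convex optimization. Tradeoffs were proved by Marsden et al. (2022), Blanchard et al. (2023), Chen and Peng (2023), and Menart et al. (2026). Their query bounds lie below the $d^{5/2}/\epsilon^2$ that noise alone forces here. Blanchard (2024) and Yu and Blanchard (2026) obtained much larger separations for feasibility problems with a separation oracle. Sharan et al. (2019) treated regression from passive samples.

We borrow four ideas. A single hidden tube is the construction of Rajaraman and Han. Charging robustly independent queries against the memory is due to Marsden et al. Blanchard (2024) multiplies such costs across nested periods. Our mistake-driven predictor is in the spirit of Hardt and Rothblum (2010).

**Notations.** $\|\cdot\|$ is the Euclidean or operator norm, $\mathbb B_d$ is the unit ball, and $P(r)=\{w:\|w\|_1\le r\}$. The letters $c,C$ denote positive absolute constants.

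## 2 Preliminaries on SZO and Filters

### 2.1 Single-Point Zeroth-Order Optimization

At step $t=1,\dots,T$, a method chooses any $x_t\in\mathbb R^d$ and observes

$$y_t=f(x_t)+\xi_t,$$

where the $\xi_t$ are independent $\mathcal N(0,1)$ variables. It then outputs $x_{T+1}$. Write $f^*=\min f$, $g(x)=f(x)-f^*$ and $g_t=g(x_t)$. The *regret* and the *squared regret* are $R_1(T)$ and $R_2(T)$, where

$$R_p(T)=\mathbb E\sum_{t=1}^T g_t^{\,p}.$$

### 2.2 Filters as Finite-Memory Methods

An *$M$-bit method* has a state $s_t\in\{0,1\}^M$, with $s_1$ fixed, and evolves by

$$x_t=X_t(s_t,\omega),\qquad s_{t+1}=S_t(s_t,y_t,\omega).\tag{2}$$

The maps $X_t,S_t$ are arbitrary measurable functions, and $\omega$ is an unlimited random seed. Dithers, gain schedules and computation within a step are therefore free. Throughout, we set

$$\ell=C_0\log(dT),\qquad \Gamma=\frac{d^2}{M\ell^4},$$

where $C_0$ is a sufficiently large absolute constant. The constants $c,C$ do not depend on $C_0$.

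**Remark 2.1 (Filters).** The method of Chen, Tang and Li queries $x_t=\bar x_t+ru_t$, with $u_t$ uniform on the sphere, and updates

$$\zeta_t=(1-\beta)\zeta_{t-1}+y_t-y_{t-1},\qquad \bar x_{t+1}=\bar x_t-\eta\tfrac dr\zeta_tu_t+\alpha(\bar x_t-\bar x_{t-1}).$$

It stores $2d+2$ numbers. Filters of order $k$, implemented with $w$-bit words, give $M=\mathcal O(kdw)$. Any design of polylogarithmic order and word length thus has $M=\tilde{\mathcal O}(d)$. Some limit on precision is unavoidable, since one real number can encode the whole history.

## 3 Instance and Algorithm Design

This section defines the hard objectives and a quadratic-memory method. It then explains the choice of parameters.

### 3.1 Nested Tubes

Fix an integer $L\ge1$, an accuracy $\epsilon>0$, and ratios $K_2,\dots,K_{L+1}\ge1$. Put $K_1=1$ and $n=\lfloor d/(L+1)\rfloor$. Split the first $(L+1)n$ coordinates of $x$ into blocks $b_1,\dots,b_{L+1}\in\mathbb R^n$, and set

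$$z_{L+2}=1\in\mathbb R,\qquad z_j=(b_j,z_{j+1}).$$

For $1\le j\le L+1$, let $W_j$ be an $n\times\dim z_{j+1}$ matrix. All entries of all $W_j$ are independent $\mathcal N(0,\frac1{16d})$. Define

$$D_j=[\,I,\,-W_j\,],\qquad e_j(x)=\|D_jz_j\|=\|b_j-W_jz_{j+1}\|.$$

The region where $e_j$ is small is *tube $j$*. The last matrix $W_{L+1}$ is a single column, the hidden target. The slopes are

$$a_{L+1}=\ell\epsilon,\qquad a_{j-1}=K_ja_j\quad(2\le j\le L+1),\qquad a_0=10a_1.$$

With $e_0(x)=\operatorname{dist}(x,\mathbb B_d)$ and $\kappa=\epsilon/2$, let

$$f=\Psi(h_0,\dots,h_{L+1}),\qquad h_j=\sqrt{a_j^2e_j^2+\kappa^2},\qquad \Psi(v)=\max_{\pi}\Big\{\langle\pi,v\rangle-\frac\kappa2\|\pi\|^2\Big\},\tag{3}$$

where $\pi$ ranges over the probability simplex. Thus $f$ is a smoothed version of $\max_j a_je_j$.

### 3.2 A Method with Quadratic Memory

The following center-of-gravity method, **CG-SZO**, belongs to the cutting-plane tradition of Agarwal et al. (2013) and Lattimore and György (2021). It measures each value only to relative accuracy, so it leaves bad points quickly.

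The method works in phases. It holds an accuracy $\epsilon$ and a baseline $B$, initially $4$ and $-7$. The routine $\mathrm{Eval}(x)$ queries $x$ repeatedly. It returns the mean of $y-B$ at the first sample size $k$ for which this mean exceeds $101\sqrt{\ell/k}$.

A phase starts from $\mathcal K=2\mathbb B_d$ and makes $\lceil d\ell\rceil$ cuts. With $J=\lceil\ell\rceil$, each cut is made as follows.

1. Use affine coordinates $w$ in which the uniform law on $\mathcal K$ has mean zero and identity covariance.
2. For $0\le i\le J$, let $U_i$ be the largest result of Eval over the vertices of $P((1+i/J)/20)$.
3. Take the first $i<J$ with $U_{i+1}\le2U_i$, or $i=0$ if there is none. Let $U=U_i$, attained at the vertex $v$.
4. Put $\rho=1/(6000J\sqrt d)$. Query $v+\rho u$ for $\lceil d^4\ell^4/U^2\rceil$ independent uniform unit vectors $u$. Let $\hat G$ be the mean of $\frac d\rho(y-B)u$.
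5. Intersect $\mathcal K$ with $\{w:\langle\hat G,w-v\rangle\le0\}$.

Let $U_{\min}$ be the smallest $U$ of the phase. If $\epsilon\le T^{-1/2}$, query the corresponding point for all remaining steps. Otherwise set $B\leftarrow B+U_{\min}-0.9\epsilon$, halve $\epsilon$, and start a new phase.

### 3.3 Derivation of the Ratios

This subsection is motivation only. Suppose a query with gap $g$ costs $g^p$. Finding a new direction inside tube $j$ takes about $d$ nats of information about $W_j$. That matrix is visible only within distance about $1/K_j$ of tube $j-1$, which leaves two strategies.

- **Small dithers.** A dither of radius $1/K_j$ yields about $a_j^2/(K_j^2d)$ nats at cost $a_j^p$. One direction then costs $d^2K_j^2/a_j^{2-p}$.
- **Long dithers inside tube $j-1$.** The method can store only about $M/d$ such directions. Each new one yields about $M/d$ nats, namely its inner products with the stored ones. So one direction of tube $j$ takes about $d^2/M\approx\Gamma$ directions of tube $j-1$.

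For the target $W_{L+1}$, each direction yields only one number, so $d$ directions are needed. The two strategies cost the same at every level when

$$K_j^{4-p}=\Gamma K_{j-1}^2\quad(2\le j\le L),\qquad K_{L+1}^{4-p}=dK_L^2.\tag{4}$$

For $p<2$ the first recursion converges to $\Gamma^{1/(2-p)}$. For $p=2$ it diverges, which is the source of the superpolynomial bound.

## 4 Theoretic Analysis

**Assumption 4.1.** The function $f:\mathbb R^d\to\mathbb R$ is convex and $1$-Lipschitz, and $\nabla f$ is $1$-Lipschitz. It has a minimizer in $\mathbb B_d$, and $|f(0)|\le1$.

Let $\mathcal F$ be the class of such functions. We begin with the two standard criteria.

**Theorem 4.2 (Regret).** *Let $M\ge d$ and $\Gamma\ge1$. Let $1\le L\le\log d$ be an integer and $T\ge d^{4L+6}$. For every $M$-bit method there is $f\in\mathcal F$ with*

$$R_1(T)\ \ge\ \ell^{-5}\,d^{4/3}\,\Gamma^{\,2/3-(2/3)^L}\sqrt T.$$

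**Theorem 4.3 (Query Complexity).** *Let $M,\Gamma,L$ be as above and $0<\epsilon\le d^{-2L-1}$. Suppose an $M$-bit method achieves $g(x_{T+1})\le\epsilon$ with probability at least $1/2$ for every $f\in\mathcal F$. Then*

$$T\ \ge\ \ell^{-9}\,d^{5/2}\,\Gamma^{\,1/2-2^{-L}}\,\epsilon^{-2}.$$

Both theorems are proved in Appendix B. They have the following consequences.

1. **Choice of $L$.** For $L=\lceil3\log\log d\rceil$, the corrections in the exponents cost only a constant factor. This gives the entries of Table 1 once $T$ or $1/\epsilon$ is at least $d^{C\log\log d}$. A constant $L$ allows polynomial $T$ and $1/\epsilon$, with an arbitrarily small loss in the exponent.

2. **Separation for filters.** Take $M=\tilde{\mathcal O}(d)$. Already $L=2$ gives $d^{14/9}\sqrt T$ and $d^{11/4}/\epsilon^2$, up to logarithms. Both exceed the best unrestricted upper bounds in Table 1.

3. **Memory of the known rates.** Regret $\tilde{\mathcal O}(d^{3/2}\sqrt T)$ requires $d^{7/4-o(1)}$ bits. The query bound of Obozov et al. requires $d^{3-\sqrt2-o(1)}$ bits. Attaining either lower bound of Rajaraman and Han would require $d^{2-o(1)}$ bits.

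For the squared regret, the memory exponent can be determined exactly.

**Theorem 4.4 (Squared Regret).**

*(a) Let $M\ge d$, $\Gamma\ge2$ and $T\ge d^{14}$. For every $M$-bit method there is $f\in\mathcal F$ with*

$$R_2(T)\ \ge\ \exp\sqrt{\tfrac1{10}\log\Gamma\cdot\log T}.$$

*(b) For $d,T\ge2$, CG-SZO uses $\mathcal O(d^2\ell^2)$ bits and has $R_2(T)=\mathcal O(d^5\ell^6)$ for every $f\in\mathcal F$.*

Part (a) is proved in Appendix B and part (b) in Appendix C. To see the separation, fix $\delta\in(0,1]$ and $k\ge1$, and take $T=\lceil d^{20k^2/\delta}\rceil$. For large $d$, every method with $d^{2-\delta}$ bits has squared regret at least $d^k$, while CG-SZO stays at $\tilde{\mathcal O}(d^5)$. In particular, no such method guarantees $\mathbb E g_t^2\le\mathrm{poly}(d,\log t)/t$ for the inputs it applies.

## 5 Conclusion

With noisy values, the small state of a filter-based method limits its performance, however the filter is designed. The loss is polynomial for regret and query complexity, and superpolynomial for squared regret. A polynomial squared regret requires essentially as much memory as a $d\times d$ matrix, and that much suffices.

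We do not show that the tradeoffs in Theorems 4.2 and 4.3 are tight. The results concern long horizons and ill-conditioned objectives, and they do not limit filters when values are exact. CG-SZO uses exact centroids and covariances, and we make no claim about its running time.

## Appendix A. Notations and Preliminary Results

Put $\Lambda=K_2\cdots K_{L+1}$. Appendices A and B assume

$$M\ge d,\qquad \Gamma\ge1,\qquad L\le\ell,\qquad \epsilon\le\frac1{d\Lambda^2}.\tag{5}$$

Then $d\ge\ell^4$ and $n\ge d/(4\ell)\ge\ell^3/4$. Let $\gamma=\sqrt{n/(16d)}$, so that $\gamma\ge1/(8\sqrt\ell)$.

Let $x^*$ be the point with $b_j=W_jz_{j+1}$ for all $j$ and with the leftover coordinates zero. Call $W=(W_j)_j$ *regular* if $\|x^*\|\le1$ and all $\|W_j\|\le1$. Say that level $j$ is *exposed* at $x$ if $\|x\|\le2$ and, when $j\ge2$, also $a_{j-1}e_{j-1}(x)\le6a_j$.

The first lemma collects the properties of the instance.

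**Lemma A.1.** *$W$ is regular with probability at least $0.92$. For regular $W$:*

*(i) $f\in\mathcal F$.*

*(ii) If $g(x)>\epsilon$, then $a_je_j(x)\le2g(x)$ for all $j$. If $g(x)\le\epsilon$, then $e_{L+1}(x)<\gamma/10$.*

*(iii) If level $j$ is not exposed at $x$, then deleting $h_j$ from (3) does not change $f(x)$. This part needs only $\|W_j\|\le1$.*

*Proof.* At $x^*$ we have $\mathbb E\|z_j\|^2=(1+\gamma^2)\mathbb E\|z_{j+1}\|^2$. Hence $\mathbb E\|x^*\|^2\le e^{1/16}-1<0.07$. Each $W_j$ has at most $d$ rows and columns, so the standard Gaussian norm bound gives $\Pr(\|W_j\|>1)\le e^{-2d}$. Markov's inequality and a union bound prove the first claim.

The gradient $\nabla\Psi(v)$ is the projection of $v/\kappa$ onto the simplex, so it is $1/\kappa$-Lipschitz. The function $\Psi$ is convex, and it is nondecreasing and $1$-Lipschitz in each argument. Also $\max v-\kappa/2\le\Psi(v)\le\max v$. The projection has entries $(v_i-\vartheta)_+/\kappa$ for some $\vartheta\ge\max v-\kappa$. So an argument that is at least $\kappa$ below the maximum can be deleted.

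(i) Since $\|D_j\|\le\sqrt2$, each $h_j$ is convex and $a_0$-Lipschitz, with $(a_0^2/\kappa)$-Lipschitz gradient. So $f$ is convex, with Lipschitz constant $a_0=10\Lambda\ell\epsilon\le1$. Its gradient has Lipschitz constant at most

$$(L+3)a_0^2/\kappa=200(L+3)\ell^2\Lambda^2\epsilon\le d\Lambda^2\epsilon\le1.$$

Every $h_j$ attains its minimum $\kappa$ at $x^*$, so $x^*$ minimizes $f$. Finally, $0\le f(0)\le2a_1\le1$.

(ii) We have $f^*\le\kappa$, and so $a_je_j(x)\le g(x)+3\epsilon/4$. Both claims follow, the second because $2/\ell<\gamma/10$.

(iii) If $\|x\|>2$, then $h_0-h_j\ge10a_1(\|x\|-1)-\sqrt2a_1(\|x\|+1)-\kappa\ge\kappa$. Otherwise $\|z_j\|^2\le5$, so $h_j\le5a_j$, while $h_{j-1}>6a_j\ge h_j+\kappa$. ∎

**Epochs.** Let $m=\lceil8M/n\rceil$, so $m\le9M/n\le d$. Set $m_j=m$ for $j\le L$ and $m_{L+1}=1$.

For each level $j$, we divide the steps $1,\dots,T+1$ into *$j$-epochs*. Each starts with the subspace $V_j=\{0\}$. The point $x_t$ is *$j$-fresh* if

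$$e_j(x_t)<\frac\gamma{10}\operatorname{dist}\big(z_{j+1}(x_t),V_j\big).\tag{6}$$

In that case $z_{j+1}(x_t)$ is added to $V_j$. A $j$-epoch is *complete* once it contains $m_j$ such points. At the end of that step, the current epochs of all levels $1,\dots,j$ are closed. The epochs are therefore nested.

For $j\ge2$, let $\delta_{j,t}$ be the component of $z_j(x_t)$ orthogonal to $V_{j-1}$. It is computed after any addition at step $t$ and before any closing. By (6),

$$\|\delta_{j,t}\|\le80\sqrt\ell\;e_{j-1}(x_t).\tag{7}$$

Define the *signal* $\sigma_{j,t}$ to be zero if level $j$ is not exposed at $x_t$. Otherwise let

$$\sigma_{1,t}=a_1e_1(x_t),\qquad \sigma_{j,t}=a_j\|\delta_{j,t}\|\quad(j\ge2).$$

**A predictor.** Fix $j$, and write $D=D_j$. Let $q$ be a nondegenerate Gaussian density for $W_j$ whose rows are independent and have a common covariance. The prior $q_0$ is of this form. For any vector $z$, put $e=\|Dz\|$ and $\hat e^2=\mathbb E_q\|Dz\|^2$. The next lemma shows that each large prediction error can be used to raise the density at the true matrix.

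**Lemma A.2.** *Let $0<\theta\le1/10$, and suppose $|e^2-\hat e^2|>\theta\hat e^2$. From $q$, $z$ and the sign of $e^2-\hat e^2$, one can compute a density $q'$ of the same form such that $q'(W_j)\ge\exp(\theta^2n/16)\,q(W_j)$.*

*Proof.* Under $q$, the vector $Dz$ is $\mathcal N(\mu,vI_n)$ for some $\mu$ and $v\ge0$. Thus $\hat e^2=\|\mu\|^2+nv$. If $\hat e=0$, then $z=0$, which contradicts the hypothesis.

Let $\lambda=\pm\theta n/(8\hat e^2)$, with the given sign. Let $q'$ be proportional to $q\exp(\lambda\|Dz\|^2)$. Since $|2\lambda v|\le\theta/4$, this is a nondegenerate Gaussian density. All its rows receive the same rank-one change of precision. Moreover,

$$\log\mathbb E_q\exp\big(\lambda(\|Dz\|^2-\hat e^2)\big)=\frac{2\lambda^2v\|\mu\|^2}{1-2\lambda v}-\frac n2\big(\log(1-2\lambda v)+2\lambda v\big)\le4\lambda^2v\hat e^2\le\frac{\theta^2n}{16}.$$

At the true matrix, $\lambda(e^2-\hat e^2)\ge\theta^2n/8$. ∎

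We call this update a *correction*. To *estimate* $\|Dz\|$, we repeat corrections until $|e^2-\hat e^2|\le\theta\hat e^2$. At that point

$$|e-\hat e|\le\theta\hat e\le2\theta e,\qquad |e^2-\hat e^2|\le2\theta e^2.\tag{8}$$

The main lemma states that a complete epoch needs many fresh points at the preceding level, or much signal. Let $m'_j=m$ for $j\le L$ and $m'_{L+1}=2$.

**Lemma A.3.** *There is an absolute constant $c_0>0$ such that the following holds with probability at least $0.99$. If $W$ is regular, then every complete $j$-epoch $[t_0,t_1]$ with $j\le L$ satisfies*

$$m'_j\,\nu+\frac1n\sum_{t_0\le t<t_1}\sigma_{j,t}^2\ \ge\ \frac{c_0m_jn}{\ell},\tag{9}$$

*and so does the first $(L+1)$-epoch if it is complete. Here $\nu$ counts the $(j-1)$-fresh points in $[t_0,t_1)$, and $\nu=0$ for $j=1$.*

*Proof.* Fix $j$, the seed $\omega$, all $W_i$ with $i\ne j$, a time $t_0$ and a state $s$. Consider the run that starts from $s$ at time $t_0$, with new epochs at levels $1,\dots,j$ and with higher levels ignored. Call it *bad* if $\|W_j\|\le1$ and its first $j$-epoch is completed at some $t_1\le T+1$ in violation of (9). We prove

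$$\Pr(\text{bad})\le\exp(-m_jn/4),\tag{10}$$

where the probability is over $W_j\sim q_0$ and the noise from time $t_0$ onward.

This suffices. Every complete $j$-epoch of the actual run is the first $j$-epoch of one such run, driven by the same noise. Since $2^M\le\exp(mn/8)$, a union bound over $j\le L$, $t_0$ and $s$ gives $L(T+1)\exp(-n/8)$. For $j=L+1$, only $t_0=1$ and $s=s_1$ are needed. The total is below $0.01$.

To prove (10), let $c_1>0$ be a small absolute constant, chosen before $C_0$. Set

$$c_0=c_1^2,\qquad k=\lfloor c_1m_jn/\ell\rfloor,\qquad \theta^2=\frac{32\ell}{c_1n}.$$

Since $n\ge\ell^3/4$, we have $\theta\le1/10$ and $k\ge m_j$. By Lemma A.2, $k$ corrections multiply $q(W_j)$ by at least $\exp(m_jn)$.

*Step 1: predicting the values from advice.* We describe a decoder that sees the observations but not $W_j$. It can compute the queries, whether level $j$ is exposed, and the subspace $V_{j-1}$. It starts from $q=q_0$ and receives two kinds of advice.

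The first kind lists the corrections. Each is specified by its time, the estimate it belongs to, and its sign.

The second kind describes $D$ on $V_{j-1}$. Whenever this space gains a Gram–Schmidt basis vector $v$, the advice gives $\langle Dv,Dv'\rangle$ for every current basis vector $v'$. These are at most $m$ numbers. For $j=L+1$, two numbers determine them all: $\|W_j\|^2$, and the inner product of $W_j$ with the first $n$ coordinates of $v$.

All these numbers lie in $[-2,2]$ and are given to accuracy $1/(15mT^2)$. So the decoder knows $\|D\bar z\|^2$ to within $1/T^2$ for every $\bar z\in V_{j-1}$ with $\|\bar z\|^2\le5$.

We claim that the decoder can compute a prediction $\hat f_t$ with

$$|f(x_t)-\hat f_t|\le40\theta\sigma_{j,t}+1/T.\tag{11}$$

If level $j$ is not exposed, Lemma A.1(iii) gives the exact value. Otherwise write $z=z_j(x_t)$ and $e=\|Dz\|$. It suffices to approximate $e$, because (3) is $a_j$-Lipschitz in $e$ and $a_j\le1$.

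First estimate $\|Dz\|$ and obtain $\hat e$. For $j=1$, (8) gives (11). For $j\ge2$, write $\delta=\delta_{j,t}$ and $\bar z=z-\delta\in V_{j-1}$. If $\delta=0$, the advice gives $e$ to within $1/T$. If $\hat e\le\|\delta\|$, then $\hat e$ has error at most $\theta\|\delta\|$.

In the remaining case, put $r=\|\delta\|/\hat e\in(0,1)$ and $w_\pm=r(z+\bar z)\pm\delta$. Polarization gives

$$e^2=\|D\bar z\|^2+\frac{\|Dw_+\|^2-\|Dw_-\|^2}{4r}.\tag{12}$$

We have $\|D(z+\bar z)\|\le2e+\sqrt2\|\delta\|\le4\hat e$, and hence $\|Dw_\pm\|\le6\|\delta\|$. Estimate both $\|Dw_\pm\|$. By (8), the fraction in (12) is obtained with error at most $36\theta\|\delta\|\hat e\le40\theta\|\delta\|e$.

Take the square root of the positive part of the resulting approximation to $e^2$. The error in the fraction contributes at most $40\theta\|\delta\|$, and the rounding of $\|D\bar z\|^2$ contributes at most $1/T$. This proves (11), with at most three estimates per step.

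*Step 2: counting the advice.* On a bad run, apply the decoder at steps $t_0,\dots,t_1-1$. There are two cases.

- (A) The $k$-th correction occurs at some step $t^*<t_1$. Stop there. Then $q(W_j)\ge\exp(m_jn)\,q_0(W_j)$.
- (B) Fewer than $k$ corrections occur. Put $t^*=t_1$, and add the $m_j$ fresh times to the advice. The points at these times satisfy (6) in succession.

The advice also records $t^*$ and the case. Since (9) fails, $m'_j\nu\le k$. So the advice has $\mathcal O(k)$ items, each with at most $\exp(C\ell)$ possible values. There are at most $\exp(Cc_1m_jn)$ such strings.

By (11) and the failure of (9), the errors $\Delta_t=f(x_t)-\hat f_t$ satisfy

$$\sum_{t_0\le t<t^*}\Delta_t^2\le S:=Cc_1m_jn.\tag{13}$$

*Step 3: changing the measure.* Fix one advice string. Extend the decoder to all observation sequences by ignoring inapplicable advice and replacing missing numbers by zero. Then $x_t$ and $\hat f_t$ are functions of the earlier observations alone. Let $E$ be the event that (13) holds together with the conclusion of the recorded case, (A) or (B). These events, over all strings, cover the bad event.

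Let $\mathbb Q$ be the law under which $W_j\sim q_0$ and $y_t=\hat f_t+\xi'_t$ for $t_0\le t<t^*$, with independent standard normal $\xi'_t$. Under $\mathbb Q$, the matrix $W_j$ is independent of the observations. It is therefore independent of the queries and of $q$.

In case (A), Markov's inequality gives $\mathbb Q(E)\le\exp(-m_jn)$.

In case (B), fix the queries and consider the listed times in order. Condition on the restriction of $W_j$ to the span of the earlier listed vectors $z_{j+1}$. Then (6) requires a standard normal vector in $\mathbb R^n$ to fall in a fixed ball of radius $\sqrt n/10$. Bounding its density by $(2\pi)^{-n/2}$ shows that this has probability at most $\exp(n/2)\,10^{-n}\le\exp(-n)$. So again $\mathbb Q(E)\le\exp(-m_jn)$.

The true law has density $Z=\exp\sum_t(\Delta_t\xi'_t-\Delta_t^2/2)$ with respect to $\mathbb Q$. On $E$,

$$Z^2\le\exp(S)\,\exp\sum_t(2\Delta_t\xi'_t-2\Delta_t^2),$$

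and the last factor has $\mathbb Q$-mean one. By Cauchy–Schwarz, $\Pr(E)\le\exp(S/2)\,\mathbb Q(E)^{1/2}$. Summing over the advice strings gives

$$\Pr(\text{bad})\le\exp\big(Cc_1m_jn-m_jn/2\big).$$

This proves (10) when $c_1$ is small enough. ∎

## Appendix B. Proofs of Theorems 4.2, 4.3 and 4.4(a)

Let $\tau$ be the first $t\le T+1$ with $g_t\le\epsilon$, and let $\tau=\infty$ if there is none.

**Proposition B.1.** *Let $p\in[0,2]$, choose the ratios by (4), and assume (5). For every $M$-bit method there is $f\in\mathcal F$ such that, with probability at least $0.9$,*

$$\tau=\infty\qquad\text{or}\qquad\sum_{t<\tau}g_t^{\,p}\ \ge\ \frac{d^2K_{L+1}^2}{\ell^9\epsilon^{2-p}}.\tag{14}$$

*Proof.* With probability at least $0.9$, $W$ is regular and the conclusion of Lemma A.3 holds. We prove (14) on this event. Averaging then gives one regular $W$ for which it holds with probability at least $0.9$.

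Suppose $\tau<\infty$. Put $H_j=d^3\Gamma^{L-j}$ for $j\le L$, and $H_{L+1}=d^2$. Define

$$E_j=K_j^{-2}\sum_{t<\tau}\min\{g_t,a_j\}^2.$$

We claim that $E_j\ge H_j/\ell^7$ for some $j$. Assume the contrary.

Let $t<\tau$, and suppose level $j\ge2$ is exposed at $x_t$. By Lemma A.1(ii), $a_{j-1}e_{j-1}(x_t)\le6\min\{g_t,a_j\}$. So (7) gives

$$\sigma_{j,t}\le480\sqrt\ell\,\min\{g_t,a_j\}/K_j.$$

The same bound holds for $j=1$, since $a_1e_1\le\min\{2g_t,4a_1\}$ at exposed points. Using $d\le4\ell n$, we obtain

$$\frac1n\sum_{t<\tau}\sigma_{L+1,t}^2\le\frac{Cn}{\ell^4},\qquad \frac1n\sum_{t<\tau}\sigma_{j,t}^2\le\frac{Cn^2}{\ell^3}\Gamma^{L-j}\quad(j\le L).\tag{15}$$

Let $A=c_0n/(\ell m)$. Then $A\ge c_0d^2/(144\ell^3M)\ge6\Gamma$. For large $C_0$, the two bounds in (15) are at most $Am/3$ and $A^2m^2\Gamma^{L-j}/36$, respectively.

By Lemma A.1(ii), the first $(L+1)$-epoch is completed by time $\tau$. Let $N_j$ count the complete $j$-epochs inside it, and put $N_0=0$. Inside any complete $j$-epoch, all $(j-1)$-epochs except possibly the last are complete.

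Applying (9) at level $L+1$ therefore gives $2m(N_L+1)+Am/3\ge Am$. Hence $N_L\ge A/6$. For $j\le L$, summing (9) over the complete $j$-epochs and dividing by $m^2$ gives

$$N_{j-1}+N_j+\frac{A^2}{36}\Gamma^{L-j}\ \ge\ AN_j.$$

If $N_j\ge\frac A6\Gamma^{L-j}$, it follows that $N_{j-1}\ge(A-1-A/6)N_j\ge\Gamma N_j$. Downward induction gives $N_0>0$, a contradiction. This proves the claim.

Finally, $\min\{g,a\}^2\le g^pa^{2-p}$. So for some $j$,

$$\sum_{t<\tau}g_t^{\,p}\ge\frac{K_j^2H_j}{\ell^7a_j^{2-p}}.$$

By (4) and $a_{j-1}=K_ja_j$, the right side is the same for every $j$. Evaluating it at $j=L+1$ gives (14). ∎

For $p\le1$, recursion (4) gives $K_j\le d$ for all $j$. Hence $\Lambda\le d^L$, and (5) holds whenever $\epsilon\le d^{-2L-1}$.

**Proof of Theorem 4.2.** Take $p=1$. Then $K_j=\Gamma^{1-(2/3)^{j-1}}$ for $j\le L$, and

$$K_{L+1}=d^{1/3}\Gamma^{2/3-(2/3)^L}.$$

Choose $\epsilon=dK_{L+1}/(\ell^{9/2}\sqrt T)$, which is at most $d^2/\sqrt T\le d^{-2L-1}$. Both alternatives in (14) give $\sum_{t\le T}g_t\ge T\epsilon$. Hence $R_1(T)\ge0.9T\epsilon\ge\ell^{-5}dK_{L+1}\sqrt T$. ∎

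**Proof of Theorem 4.3.** Take $p=0$. Then $K_j=\Gamma^{1/2-2^{-j}}$ for $j\le L$, and

$$K_{L+1}^2=d^{1/2}\Gamma^{1/2-2^{-L}}.$$

By hypothesis, $\tau<\infty$ with probability at least $1/2$. So the second alternative in (14) has positive probability. Its left side is $\tau-1\le T$. ∎

**Proof of Theorem 4.4(a).** Take $p=2$ and

$$k=\Big\lfloor\sqrt{\log T/(10\log\Gamma)}\Big\rfloor,\qquad L=k+1\le\ell.$$

Recursion (4) gives $K_j^2=\Gamma^{j-1}$ for $j\le L$ and $K_{L+1}^2=d\Gamma^k$. So $\Lambda^2=d\,\Gamma^{k(k+3)/2}$. Choose $\epsilon=1/(d\Lambda^2)$.

Since $\Gamma^{k(k+4)}\le\Gamma^{5k^2}\le\sqrt T$ and $d^7\le\sqrt T$, we have $T\epsilon^2\ge d^3\Gamma^k$. Both alternatives in (14) therefore give $\sum_{t\le T}g_t^2\ge d^3\Gamma^k/\ell^9$. Using $d\ge\ell^4$ and $\Gamma\le d/\ell^4$,

$$R_2(T)\ge\frac{0.9\,d^3\Gamma^k}{\ell^9}\ge\Gamma^{k+1}\ge\exp\sqrt{\tfrac1{10}\log\Gamma\cdot\log T}.\qquad∎$$

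## Appendix C. Proof of Theorem 4.4(b)

We use two facts about a convex body whose uniform law has mean zero and identity covariance.

- It contains $\mathbb B_d$ and lies in $(d+1)\mathbb B_d$ (Kannan et al., 1995).
- Every halfspace containing a point of norm at most $r$ holds at least a fraction $1/e-r$ of its volume (Bertsimas and Vempala, 2004).

By the first fact, all queries lie in $2\mathbb B_d$, so $g_t\le3$. Failure events of total probability $\mathcal O(1/T)$ thus add only $\mathcal O(1)$ to $R_2(T)$.

We show by induction that every phase starts with $f^*-B\in[\epsilon,2\epsilon]$. This holds initially because $f^*\in[-2,1]$. Within a phase, $F=f-B$ then satisfies $\max\{\epsilon,g\}\le F\le11$ on $2\mathbb B_d$. Also $\epsilon\ge1/(2\sqrt T)$.

*Evaluations.* Except with probability $1/T$, the mean of the noise over every interval of $k$ steps is at most $\frac12\sqrt{\ell/k}$ in absolute value, for all $k$. Then $\mathrm{Eval}(x)$ returns $F(x)$ with relative error at most $1/100$. It uses at most $1+C\ell/F(x)^2$ queries, so it adds $\mathcal O(\ell)$ to $\sum_tg_t^2$.

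*One cut.* Write $\phi(w)$ for $F$ in the current coordinates. The numbers $U_i$ lie in $[0.99\epsilon,12]$, so they cannot double $J$ times. The index in step 3 therefore exists.

A convex function on a polytope is maximized at a vertex. Hence $0\le\phi\le3U$ on the next cross-polytope, which contains the ball of radius $300\rho$ about $v$. Convexity then gives $\|\nabla\phi\|\le U/(50\rho)$ on the ball of radius $\rho$ about $v$.

Let $G$ be the mean of $\nabla\phi$ over this smaller ball. Averaging the gradient inequality and using Jensen's inequality gives

$$\phi(w)\ge\phi(v)+\langle G,w-v\rangle-U/50\qquad\text{for all }w.\tag{16}$$

The estimator in step 4 has mean $G$ (Flaxman et al., 2005). Fix $w\in\mathcal K$, so that $\|w-v\|\le d+2$. Each term $\frac d\rho(y-B)\langle u,w-v\rangle$ has subexponential norm at most $C\ell d^2$. By Bernstein's inequality,

$$|\langle\hat G-G,w-v\rangle|\le U/20\tag{17}$$

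except with probability $2\exp(-c\ell^2)$. Fix a minimizer $x^*\in\mathbb B_d$. We require (17) at every cut, for each vertex of $x^*+P(\epsilon/20)$ that still lies in $\mathcal K$. The total failure probability is at most $1/T$.

*One phase.* Suppose every point $v$ selected in a phase has gap greater than $\epsilon/4$. Let $w$ be one of the vertices just described. Its gap is at most $\epsilon/20$, and $\phi(v)\le g(v)+2\epsilon\le9g(v)$. Hence

$$\phi(v)-\phi(w)\ge0.8\,g(v)\ge0.088\,U.$$

By (16) and (17), $\langle\hat G,w-v\rangle\le-0.018\,U$. So every cut keeps $x^*+P(\epsilon/20)$, whose volume is at least $(\epsilon/(10d))^d$.

On the other hand, $\|v\|\le1/10$, so every cut keeps at most $3/4$ of the volume of $\mathcal K$. After $\lceil d\ell\rceil$ cuts, the volume is at most $4^d(3/4)^{d\ell}<(\epsilon/(10d))^d$. This is a contradiction.

Thus some selected point has gap at most $\epsilon/4$, and

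$$-0.02\epsilon\le U_{\min}-(f^*-B)\le0.28\epsilon.$$

The updated baseline satisfies $f^*-B\in[0.62\epsilon,0.92\epsilon]$, which restores the invariant for $\epsilon/2$. The point attaining $U_{\min}$ has gap at most $\epsilon$.

*Cost.* The queries of step 4 have gap at most $3U$. Including the evaluations, each cut therefore adds $\mathcal O(d^4\ell^4)$ to $\sum_tg_t^2$. There are $\mathcal O(d\ell)$ cuts per phase and $\mathcal O(\ell)$ phases. The final repeated point adds at most $1$, and reaching the horizon earlier only shortens the sum. Hence $R_2(T)=\mathcal O(d^5\ell^6)$.

*Memory.* The state holds the cuts of the current phase, one running vector sum and $\mathcal O(\ell)$ scalars. The body $\mathcal K$ and its coordinates are recomputed from the cuts, and the dithers are read from $\omega$.

Round every stored real number to a multiple of $e^{-\ell}$ and clip it at $\pm e^{\ell}$. Clipping does not occur on the events above. Rounding changes the mean in Eval, the baseline, and each inner product $\langle\hat G,w-v\rangle$ by at most $C\ell d^3e^{-\ell}$. This is absorbed by the slack in the inequalities above. The state has $\mathcal O(d\ell)\cdot\mathcal O(d\ell)=\mathcal O(d^2\ell^2)$ bits. ∎
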